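\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\calR}{\mathcal{R}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\tild}[1]{\widetilde{#1}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Lk}{Lk}

\title[Local quasiconvexity in negatively curved 2-complexes]{Local quasiconvexity in 2-complexes of negative irreducible curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wilton assigned to each finite 2-complex a computable rational number, its maximal irreducible curvature, and conjectured that the fundamental group is hyperbolic and locally quasiconvex whenever this number is negative. Linton proved this for one-relator complexes. We prove the conjecture for all finite 2-complexes, with a quasiconvexity constant that is linear in the total length of the generators of the subgroup. The proof adapts the free factor argument used by Kapovich and Myasnikov, and by Bering and Lazarovich, to stabilize ascending chains of subgroups.
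\end{abstract}

\maketitle

\section{Introduction}

Can Euler characteristics detect that a group is hyperbolic? Let $X$ be a finite 2-complex. If a torus, or the mapping torus of an injective endomorphism of a free group, maps $\pi_1$-injectively to $X$, then $\pi_1(X)$ is either not hyperbolic or not \emph{locally quasiconvex}: some finitely generated subgroup fails to be quasiconvex. These spaces have Euler characteristic zero. Wise~\cite{wise-invitation} proposed that a uniform negative bound on the Euler characteristics of the complexes immersing in $X$ should remove every obstruction.

Building on his work with Louder~\cite{LW-uniform}, Wilton~\cite{wilton-survey} made such a bound into an invariant. The \emph{maximal irreducible curvature} $\rho_+(X)$ is the supremum of the Euler characteristic per unit area over the irreducible complexes that map essentially to $X$. The maps may branch over the centres of 2-cells, and the 2-cells are counted with their degrees. The details are recalled in Section~\ref{sec:patterns}. Wilton proved that $\rho_+(X)$ is rational and computable~\cite{wilton-rationality}, and conjectured that $\pi_1(X)$ is hyperbolic and locally quasiconvex if $\rho_+(X)<0$~\cite{wilton-survey}.

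Our approach comes from a different problem. Takahasi~\cite{takahasi} and Higman~\cite{higman} showed that ascending chains of subgroups of bounded rank in a free group stabilize. Kapovich and Myasnikov~\cite{KM} proved this with Stallings graphs, and Bering and Lazarovich~\cite{BL} carried their argument over to free subgroups of surface and 3-manifold groups. The argument has three steps. One first arranges that a fixed subgroup lies in no proper free factor of the later ones. The core of a later subgroup then cannot be cut at any place that the fixed core avoids, and together with the rank this bounds its size. The pigeonhole principle finishes the proof. We follow these steps in a 2-complex, keeping track of how the bound depends on the fixed core. The dependence is linear, and this settles the conjecture.

\begin{theorem}\label{main}
Let $X$ be a finite connected 2-complex with $\rho_+(X)<0$. Then $\pi_1(X)$ is hyperbolic and locally quasiconvex.

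More precisely, there is a constant $D$ with the following property. If $H\le\pi_1(X,o)$ is generated by edge loops of total length $N\geq1$, then the orbit $H\tilde o$ is $DN$-quasiconvex in the 1-skeleton of the universal cover.
\end{theorem}

The closest earlier results concern one-relator groups. Louder and Wilton showed that a one-relator complex has negative irreducible curvature exactly when its relator has primitivity rank at least three~\cite{LW-negative,LW-uniform}. Linton proved that these groups are hyperbolic~\cite{linton-hierarchies} and later that they are locally quasiconvex~\cite{linton-tori}, using one-relator hierarchies and the structure of mapping tori. A recent preprint~\cite{openai} proves hyperbolicity for all one-relator groups without Baumslag--Solitar subgroups. For a general complex with $\rho_+(X)<0$ the fundamental group was known to be coherent~\cite{LW-uniform,wilton-survey}, but to our knowledge even its hyperbolicity was open.

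Local quasiconvexity was also known under several more restrictive local tests. McCammond and Wise~\cite{mccammond-wise} obtained it from a perimeter condition. Wise~\cite{wise-sectional} obtained it for complexes of negative sectional curvature that are in addition piecewise Euclidean and nonpositively curved. We remove this additional hypothesis.

\begin{corollary}\label{sectional}
The fundamental group of a finite connected angled 2-complex of negative sectional curvature is hyperbolic and locally quasiconvex.
\end{corollary}

To prove Theorem~\ref{main} we show that subgroups have cores of linear size. Write $|\Theta|$ for the number of edges of a graph $\Theta$.

\begin{theorem}\label{cores}
Let $X$ be a finite connected 2-complex with $\rho_+(X)<0$. There is a constant $C$ with the following property. Let $\Theta\to X$ be a morphism from a finite connected graph with at least one edge. Then it factors through an immersion $Y\to X$, where $Y$ is a connected 2-complex with at most $C|\Theta|$ cells, $\pi_1(\Theta)\to\pi_1(Y)$ is surjective, and $\pi_1(Y)\to\pi_1(X)$ is injective.
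\end{theorem}

When $\Theta$ is a null-homotopic loop, Theorem~\ref{cores} bounds the number of distinct cells needed to fill it. This is enough for hyperbolicity, a principle that appears in work of Kielak and Kropholler~\cite{KK}. When $\Theta$ consists of generators of $H$ and a path that travels far from $H$, the linear bound forces $Y$ to have a narrow neck far from the base point. A variant of Theorem~\ref{cores} for disconnected graphs shows that such a neck carries no essential loop, and quasiconvexity follows.

The same estimate gives a version of Takahasi's theorem.

\begin{theorem}\label{chains}
Let $X$ be a finite connected 2-complex with $\rho_+(X)<0$. A finitely generated subgroup $H\le\pi_1(X)$ has only finitely many overgroups $K\le \pi_1(X)$ of rank at most $r$ such that $H$ lies in no proper free factor of $K$. Every ascending chain of subgroups of bounded rank in $\pi_1(X)$ stabilizes.
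\end{theorem}

Given Theorem~\ref{main}, the last assertion also follows from the chain condition for locally quasiconvex subgroups proved by Bering, Heikamp, Kohav, Lazarovich, and Munro~\cite{BHKLM}. See also Kohav and Lazarovich~\cite{KL} for chains of free quasiconvex subgroups.

\bigskip

Several of our tools are borrowed. Unfolding at cut vertices of links goes back to Whitehead. Its use to bound the size of a subgroup's presentation complex is due to Louder and Wilton~\cite{LW-uniform}, as is the encoding of branched complexes by a finite linear system. That system was developed further by Wilton~\cite{wilton-rationality}, whose origamis certify $\pi_1$-injectivity by local data. We use a different certificate, modelled on Benois's saturation procedure~\cite{benois}, and give all proofs. The new points are the relative estimate, Proposition~\ref{size}, and its geometric consequences.

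The hypothesis cannot be weakened to $\rho_+(X)\le 0$, as the torus shows. It does matter for our proof that branching is allowed in the definition of $\rho_+$. Wise's negative immersions~\cite{wise-invitation} and the uniform negative immersions of Louder and Wilton~\cite{LW-uniform} test only unbranched maps. For one-relator complexes the latter condition is equivalent to $\rho_+(X)<0$. For general complexes we do not settle the conjecture under these unbranched hypotheses.

\section{Avoiding free factors}\label{sec:factors}

In this section we show that a smallest complex filled by a given graph can be unfolded until it is irreducible away from that graph. No curvature assumption is used.

We use Serre's conventions for graphs. An oriented edge $e$ has a reverse $\bar e\neq e$ and an initial vertex $\iota(e)$, and morphisms take edges to edges. A \emph{2-complex} $Y$ is a graph $Y^1$ together with an immersion $S_Y\to Y^1$, where $S_Y$ is a disjoint union of cycles, one for each 2-cell. The vertices of $S_Y$ are the \emph{corners} of $Y$ and its oriented edges are the \emph{sides}. A \emph{morphism} of 2-complexes is a compatible pair of graph morphisms that maps each of these cycles isomorphically to another. It is an \emph{immersion} if it is an immersion on 1-skeleta and distinct corners at a vertex have distinct images.

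The \emph{link} of a vertex $v$ has a vertex for each oriented edge starting at $v$. It has an edge for each corner at $v$, joining the images of the two sides that start at this corner. The valence of $e$ in the link is therefore the number of sides over $e$. We call a link \emph{irreducible} if it is nonempty and connected, has no cut vertex, and has no vertex of valence less than two.

The \emph{complexity} of a finite 2-complex is the pair consisting of its number of 2-cells and its number of edges, ordered lexicographically. Suppose that $Y$ is finite and that a morphism $Y\to Z$ is not an immersion. Either two oriented edges have the same initial vertex and the same image, or two 2-cells have the same image and the same attaching map. Identifying them is a \emph{fold}~\cite{stallings}. The morphism factors through the fold, and the fold is surjective on fundamental groups and lowers the complexity.

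Fix a connected 2-complex $Z$ and a morphism $\Theta\to Z$, where $\Theta$ is a finite graph. We always assume that every component of $\Theta$ contains an edge, and that one component $\Theta_0$ is distinguished and has a base vertex. A \emph{factorization} is a factorization $\Theta\to Y\to Z$ of this morphism through a finite connected 2-complex. It \emph{fills} if the image of $\pi_1(\Theta_0)$ lies in no proper free factor of $\pi_1(Y)$, and every other component of $\Theta$ has nontrivial image in $\pi_1(Y)$. The vertices and edges in the image of $\Theta$ are \emph{marked}.

A family $\calY$ of filling factorizations is \emph{closed} if it has the following two properties.
\begin{enumerate}
\item It contains every fold of each of its members.
\item Let $Y\in\calY$, and let $Y'$ be a factorization with a morphism $Y'\to Y$ that commutes with the maps from $\Theta$ and to $Z$. If this morphism is an isomorphism on fundamental groups, then $Y'\in\calY$.
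\end{enumerate}

\begin{lemma}\label{unfolding}
Let $Y$ have least complexity in a nonempty closed family $\calY$. Then $Y\to Z$ is an immersion, and every unmarked edge of $Y$ lies on a 2-cell. Moreover, there is a surjective morphism $Y'\to Y$ such that:
\begin{enumerate}[label=(\roman*)]
\item it is a homotopy equivalence on 1-skeleta and a bijection on 2-cells;
\item every marked vertex has exactly one preimage;
\item every preimage of an unmarked vertex has an irreducible link.
\end{enumerate}
\end{lemma}

\begin{proof}
No fold of $Y$ is possible, so $Y\to Z$ is an immersion.

Let $W\in\calY$. Let $x$ be either the midpoint of an unmarked edge lying on no 2-cell, or an unmarked vertex with disconnected link. Splitting $x$ into two points, according to a separation of its link, gives a space $W^x$. The space $W$ is recovered by identifying these two points, and $\Theta$ lifts to $W^x$.

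\begin{claim}\label{cut}
The space $W^x$ has two components. One contains all of $\Theta$, and the other is simply connected.
\end{claim}

\begin{proof}[Proof of claim]\renewcommand{\qedsymbol}{$\lozenge$}
If $W^x$ were connected, then $\pi_1(W)=\pi_1(W^x)*\mathbb Z$, and $\pi_1(\Theta_0)$ would map into a proper free factor. So $W$ is a wedge $W_1\vee W_2$, with $\Theta_0$ mapping to $W_1$. For the same reason $\pi_1(W_2)$ is trivial. The other components of $\Theta$ have nontrivial image in $\pi_1(W)$, so they also map to $W_1$.
\end{proof}

If an unmarked edge of $Y$ lay on no 2-cell, we could delete it together with the simply connected component given by Claim~\ref{cut}. The result would be a member of $\calY$ of smaller complexity. So every unmarked edge of $Y$ lies on a 2-cell.

Now consider any $W\in\calY$ that has as many 2-cells as $Y$, and in which every unmarked edge lies on a 2-cell. Let $v$ be an unmarked vertex of $W$. All edges at $v$ are unmarked, and there is at least one. The link of $v$ is connected, since otherwise Claim~\ref{cut} would let us discard a part of $W$ containing a 2-cell. The link has no vertex of valence one, since otherwise we could collapse a 2-cell through an unmarked free edge. Hence the link is irreducible unless it has a cut vertex.

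Suppose that $e$ is a cut vertex. Write the link as a union of subgraphs $L'$ and $L''$ that meet exactly in $e$, each containing some other vertex. We \emph{unfold} $W$ as follows. Replace $v$ by two vertices $v'$ and $v''$. Assign the corners at $v$, and the oriented edges other than $e$ starting at $v$, to $v'$ or $v''$ according to whether they lie in $L'$ or $L''$. Replace $e$ by edges $e'$ and $e''$ that start at $v'$ and $v''$ and have the same terminal vertex. If $e$ is a loop, this is the vertex to which $\bar e$ was assigned. Finally, assign each side over $e$ to $e'$ or $e''$ according to its initial corner.

Folding $e'$ with $e''$ recovers $W$. This fold is a homotopy equivalence of 1-skeleta because $v'\ne v''$. The graph $\Theta$ lifts because $v$ and $e$ are unmarked, so the unfolded complex belongs to $\calY$. Both $e'$ and $e''$ lie on 2-cells, because the link was connected. The preceding paragraphs therefore apply to the unfolded complex.

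Starting from $Y$, unfold at unmarked vertices for as long as possible. Each step adds an edge and leaves the number of sides unchanged. As every unmarked edge carries a side, the process stops. The final complex is $Y'$.
\end{proof}

\section{Branched complexes and vertex patterns}\label{sec:patterns}

From now on $X$ is a finite connected 2-complex with base vertex $o$, and $m\geq1$ is an upper bound for the lengths of its attaching maps. We first recall the curvature condition, and then turn it into an inequality that can be summed over vertices.

A \emph{branched complex over $X$} is a commutative square of graph morphisms
\[
\begin{tikzcd}
S\arrow[r]\arrow[d] & \Delta\arrow[d]\\
S_X\arrow[r] & X^1
\end{tikzcd}
\]
in which $\Delta$ is finite and connected, $S$ is a finite union of cycles, and $S\to S_X$ is an immersion. Corners, sides and links are defined as before. The \emph{weight} of a corner is $1/\ell$, where $\ell$ is the length of the cycle of $S_X$ that contains its image. The \emph{area} is the sum of the weights, which equals the sum of the degrees of the cycles of $S$ over $S_X$. Put
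\[
\tau(\Delta,S)=\Area(\Delta,S)+\chi(\Delta).
\]
When all the degrees are one, these are the number of 2-cells and the Euler characteristic.

The branched complex is \emph{essential} if $\Delta\to X^1$ factors as a $\pi_1$-injective morphism $\Delta\to\Gamma$ followed by an immersion of graphs, in such a way that no two corners have the same image in both $\Gamma$ and $S_X$. It is \emph{visibly irreducible} if all its links are irreducible. The invariant $\rho_+(X)$ is the supremum of $\tau/\Area$ over the essential branched complexes that are irreducible, a class which includes the visibly irreducible ones~\cite{wilton-survey,wilton-rationality}. So if $\rho_+(X)<0$, there is $\epsilon>0$ such that
\begin{equation}\label{negative}
\tau(\Delta,S)\le-\epsilon\Area(\Delta,S)
\end{equation}
for every essential, visibly irreducible branched complex over $X$. We assume \eqref{negative} until the proof of Corollary~\ref{sectional}, and use nothing else about $\rho_+$.

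Let $f\colon\Delta\to\Gamma$ be a morphism of graphs. A \emph{null path} is a nonempty reduced edge path in $\Delta$ whose image is a null-homotopic loop. The morphism is $\pi_1$-injective on every component exactly when no null path is closed. A null path is an \emph{excursion} if it has the form $a\,q\,\bar b$, where $a$ and $b$ are edges with $f(a)=f(b)$, and $q$ is empty or a null path. Every null path is a concatenation of excursions. To see this, lift its image to the universal cover of $\Gamma$ and cut at each return to the starting vertex.

A \emph{vertex pattern} over a vertex $x$ of $X$ consists of the following data.
\begin{enumerate}
\item A nonempty set of corners at $x$, partitioned into \emph{nodes}.
\item A partition of the sides that start at these corners into \emph{germs}. The sides in a germ $a$ must lie over a single oriented edge of $X$ and start in a single node, denoted $\iota(a)$.
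\item Two sets $Q^+$ and $Q^-$ of ordered pairs of germs. The two germs in each pair must lie over the same oriented edge.
\end{enumerate}
Each node has a link, whose vertices are the germs starting at it and whose edges are its corners. A \emph{chain} is a nonempty sequence $(a_1,b_1),\dots,(a_r,b_r)$ in $Q^+$ with $\iota(b_i)=\iota(a_{i+1})$ and $b_i\ne a_{i+1}$ for $1\le i<r$. We impose three conditions on the data.
\begin{enumerate}[label=(P\arabic*)]
\item The link of every node is irreducible.
\item No chain satisfies $\iota(a_1)=\iota(b_r)$.
\item Let $c,d$ be germs over the same oriented edge. Then $(c,d)\in Q^-$ if $c\neq d$ and $\iota(c)=\iota(d)$. The same holds if some chain satisfies $\iota(a_1)=\iota(c)$, $\iota(b_r)=\iota(d)$, $a_1\ne c$ and $b_r\ne d$.
\end{enumerate}
One should think of $Q^+$ as recording the excursions that leave a vertex, and of $Q^-$ as recording the excursions whose first edge arrives there.

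There are only finitely many vertex patterns. For a pattern $P$, let $\Area(P)$ be the total weight of its corners, and put
\[
\tau(P)=\Area(P)+\#\{\text{nodes}\}-\tfrac12\#\{\text{germs}\}.
\]
Each oriented edge $e$ of $X$ that lies under a germ of $P$ determines an \emph{edge pattern} of $P$. It consists of $e$, the germs over $e$, and the restrictions of $Q^+$ and $Q^-$ to these germs. The \emph{reverse} $\bar s$ of an edge pattern $s$ is obtained by reversing $e$ and all the sides, and exchanging $Q^+$ with $Q^-$.

\begin{lemma}\label{potential}
There is a real function $\mu$ on the set of edge patterns and their reverses such that $\mu(\bar s)=-\mu(s)$, and such that every vertex pattern $P$ satisfies
\[
\tau(P)+\epsilon\Area(P)\le\sum_{s}\mu(s),
\]
where the sum is over the edge patterns of $P$.
\end{lemma}

\begin{proof}
Let $n_s(P)\in\{0,1\}$ record whether $s$ is an edge pattern of $P$. Suppose that nonnegative integers $x_P$ satisfy
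\begin{equation}\label{gluing}
\sum_P x_P\bigl(n_s(P)-n_{\bar s}(P)\bigr)=0\qquad\text{for all }s.
\end{equation}
Take $x_P$ copies of each pattern $P$, and match the occurrences of each $s$ bijectively with those of $\bar s$.

The copies and the matched pairs are the vertices and edges of a graph $\Gamma$ that immerses in $X^1$. The nodes and germs of the copies are the vertices and oriented edges of a graph $\Delta$, with reversal given by the matching. In the same way, their corners and sides form a union of cycles $S$ that immerses in $S_X$. We have morphisms $S\to\Delta\to\Gamma$, and no two corners have the same image in both $\Gamma$ and $S_X$. All links are irreducible by (P1).

\begin{claim}\label{certificate}
Let $a_1q_1\bar b_1\cdots a_rq_r\bar b_r$ be a null path for $\Delta\to\Gamma$, written as a concatenation of excursions. Then $(a_1,b_1),\dots,(a_r,b_r)$ is a chain in the copy where the path starts.
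\end{claim}

\begin{proof}[Proof of claim]\renewcommand{\qedsymbol}{$\lozenge$}
We use induction on the length of the path. The germs $c=\bar a_i$ and $d=\bar b_i$ belong to a single copy and lie over the same oriented edge. If $q_i$ is empty, then $\iota(c)=\iota(d)$, and $c\neq d$ because the path is reduced. Otherwise, by induction, $q_i$ gives a chain running from $\iota(c)$ to $\iota(d)$. Since the path is reduced, the first germ of this chain is not $c$ and its last germ is not $d$. In both cases (P3) gives $(c,d)\in Q^-$. The matching exchanges $Q^-$ and $Q^+$, so $(a_i,b_i)\in Q^+$. The conditions relating $b_i$ to $a_{i+1}$ hold because the path is reduced.
\end{proof}

By Claim~\ref{certificate} and (P2), no null path is closed. Each component of $\Delta$, with the cycles that map to it, is therefore an essential, visibly irreducible branched complex. Summing \eqref{negative} over the components gives
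\begin{equation}\label{cone}
\sum_P x_P\bigl(\tau(P)+\epsilon\Area(P)\bigr)\le0.
\end{equation}

The nonnegative real solutions of \eqref{gluing} form a rational polyhedral cone. This cone is spanned by its integer points, so all of its points satisfy \eqref{cone}. By Farkas' lemma there are real numbers $y_s$ with
\[
\tau(P)+\epsilon\Area(P)\le\sum_s y_s\bigl(n_s(P)-n_{\bar s}(P)\bigr)\qquad\text{for all }P.
\]
Take $\mu(s)=y_s-y_{\bar s}$.
\end{proof}

\begin{proposition}\label{size}
There is a constant $C_0$, depending only on $X$, with the following property. Let $Z$ be a connected covering space of $X$, and let $Y$ have least complexity in a nonempty closed family of factorizations of $\Theta\to Z$. Then $Y$ has at most $C_0\bigl(|\Theta|+b_1(Y)\bigr)$ cells.
\end{proposition}

\begin{proof}
Let $Y'\to Y$ be given by Lemma~\ref{unfolding}, and let $f\colon\Delta\to\Gamma$ be the induced map of 1-skeleta. The map $Y\to X$ is an immersion. So the corners at a vertex of $Y$, and the sides starting at them, can be identified with their images in $X$.

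We associate a vertex pattern $P_v$ with each unmarked vertex $v$ of $Y$. Its corners are the corners at $v$. Its nodes are the vertices of $\Delta$ over $v$, and its germs are the oriented edges of $\Delta$ starting at these vertices. We identify nodes and germs with their sets of corners and sides, which are nonempty by Lemma~\ref{unfolding}(iii). Put $(a,b)\in Q^+$ if there is an excursion $a\,q\,\bar b$ for $f$. Put $(c,d)\in Q^-$ if there is an excursion $\bar c\,q\,d$.

Condition (P1) is Lemma~\ref{unfolding}(iii). The excursions belonging to a chain concatenate to a null path $q$ from $\iota(a_1)$ to $\iota(b_r)$. Since $f$ is $\pi_1$-injective, $q$ is not closed, and (P2) follows. Under the hypotheses of (P3), the path $\bar c\,d$ or $\bar c\,q\,d$ is reduced. Moreover $f(c)=f(d)$, because $\Gamma$ immerses in $X^1$. So this path is an excursion, and (P3) follows. By construction, an edge of $Y$ with two unmarked endpoints determines mutually reverse edge patterns at its two ends.

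Since $\chi(\Delta)=\chi(\Gamma)$, we have
\[
\chi(Y)+\epsilon\Area(Y)=\sum_{v}\Bigl((1+\epsilon)w(v)+\#f^{-1}(v)-\tfrac12\#\{a:f(\iota(a))=v\}\Bigr),
\]
where $v$ runs over the vertices of $Y$ and $w(v)$ is the total weight of the corners at $v$. The term of a marked vertex is at most $(1+\epsilon)\Area(X)+1$. The term of an unmarked vertex is $\tau(P_v)+\epsilon\Area(P_v)$, which we bound using Lemma~\ref{potential}. The values of $\mu$ cancel in pairs, except on edges that have a marked endpoint. There are at most $2|\Theta|$ marked vertices, and their valences are bounded by those in $X$. Hence
\[
\chi(Y)+\epsilon\Area(Y)\le C_1|\Theta|
\]
for a constant $C_1$ depending only on $X$.

As $\chi(Y)\geq-b_1(Y)$, the complex $Y$ has at most $(C_1|\Theta|+b_1(Y))/\epsilon$ two-cells. Every edge is marked or lies on a 2-cell, so $Y$ has at most $|\Theta|+m\Area(Y)$ edges. The number of vertices exceeds the number of edges by at most one.
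\end{proof}

\section{Cores of subgroups}

For $H\le\pi_1(X,o)$, let $X_H$ be the corresponding covering space. Its base vertex is again denoted $o$. Put $C=2C_0$. We will need the following form of Theorem~\ref{cores}, in which the graph may be disconnected.

\begin{theorem}\label{relative cores}
Let $\Theta\to X_H$ be a morphism from a finite graph. Suppose that $\pi_1(\Theta_0)\to H$ is surjective, and that every other component of $\Theta$ has nontrivial image in $H$. Then there is a factorization $\Theta\to Y\to X_H$ such that $Y$ has at most $C|\Theta|$ cells and $Y\to X_H$ is an immersion inducing an isomorphism of fundamental groups.
\end{theorem}

\begin{proof}
Let $\calR$ be a finite subset of the kernel of $\pi_1(\Theta_0)\to H$. Let $\calY_\calR$ be the family of factorizations for which $\pi_1(\Theta_0)\to\pi_1(Y)$ is surjective and kills $\calR$. These factorizations fill, and the family is closed.

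To see that it is nonempty, join the other components of $\Theta$ to $\Theta_0$ by paths mapping to $X_H$, and call the resulting connected graph $\Theta^+$. Since $\pi_1(\Theta_0)$ maps onto $H$, we can enlarge $\calR$ to a finite subset $\calR^+$ of the kernel of $\pi_1(\Theta^+)\to H$ such that $\pi_1(\Theta_0)$ maps onto $\pi_1(\Theta^+)/\langle\!\langle\calR^+\rangle\!\rangle$. In the 1-skeleton of $X_H$, each element of $\calR^+$ is a product of conjugates of boundaries of 2-cells. For each factor of each product, attach to the base vertex of $\Theta^+$ a copy of the conjugating path with a copy of the 2-cell at its end. This does not change the fundamental group. Now fold until the map to $X_H$ is an immersion. Immersions of graphs are $\pi_1$-injective, so the product expressions hold in the 1-skeleton of the folded complex. That complex therefore kills $\calR^+$ and belongs to $\calY_\calR$.

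Let $Y_\calR$ have least complexity in $\calY_\calR$. It immerses in $X_H$, and $b_1(Y_\calR)\le b_1(\Theta_0)\le|\Theta|$. By Proposition~\ref{size} it has at most $C|\Theta|$ cells. Since $X_H$ is locally finite, there are only finitely many factorizations of this size up to isomorphism. Let $\calR$ run through an increasing sequence of finite sets that exhausts the kernel. Some factorization $Y$ occurs infinitely often. For this $Y$, the surjection $\pi_1(\Theta_0)\to\pi_1(Y)$ kills the whole kernel, so $\pi_1(Y)\to H$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cores}]
Let $H$ be the image of $\pi_1(\Theta)$. Lift $\Theta$ to $X_H$ and apply Theorem~\ref{relative cores}.
\end{proof}

\begin{corollary}\label{short loops}
Suppose that $H$ is generated by edge loops at $o$ of total length $N\geq1$. Let $c$ be a closed edge path of length $\ell$ in $X_H$ that is not null-homotopic. Then every vertex of $c$ is within distance $C(N+\ell)$ of $o$.
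\end{corollary}

\begin{proof}
Apply Theorem~\ref{relative cores} to the disjoint union of a wedge of the generating loops and a cycle mapping to $c$. The complex $Y$ is connected and has at most $C(N+\ell)$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chains}]
Let $\Theta$ be a wedge of loops generating $H$, with at least one edge, and let $K$ be as in the statement. Consider the factorizations of $\Theta\to X_K$ for which $\pi_1(Y)\to K$ is an isomorphism. They fill, by the assumption on $K$, and they form a closed family. The family is nonempty, as one sees by applying Theorem~\ref{relative cores} to the wedge of $\Theta$ with loops generating $K$. By Proposition~\ref{size} it has a member with at most $C_0(|\Theta|+r)$ cells. Only finitely many based complexes over $X$ are this small, and each determines $K$. This proves the first assertion.

Suppose that $H_1<H_2<\cdots$ is a strictly ascending chain of subgroups of rank at most $r$. Fix an index $j$ and an infinite set $I$ of indices. For each $i\in I$ with $i\geq j$, choose a free factor of $H_i$ of least rank that contains $H_j$. By Grushko's theorem it has rank at most $r$, and $H_j$ lies in none of its proper free factors. By the first assertion, a single subgroup $F\geq H_j$ is chosen for infinitely many $i\in I$.

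Applying this once gives a subgroup $F_1$ that is a free factor of $H_i$ for all $i$ in an infinite set $I_1$. Choose $j\in I_1$ with $H_j\ne F_1$. Applying it again gives $F_2\geq H_j>F_1$ that is a free factor of $H_i$ for all $i$ in an infinite set $I_2\subseteq I_1$. By Kurosh's theorem $F_1$ is a free factor of $F_2$, and so it has smaller rank. Repeating the step eventually produces a free factor of some $H_i$ of rank greater than $r$, which is impossible.
\end{proof}

\section{Geodesic triangles}

Let $\tild X$ be the universal cover of $X$, and let $d$ be the path metric on its 1-skeleton. In this section we prove that this metric is hyperbolic. The first lemma will be used again for quasiconvexity.

A \emph{height function} on a 2-complex $W$ is an integer-valued function $h$ on the vertices that changes by at most one along each edge. For an integer $j$, let $W_j$ be the subgraph spanned by the vertices with $|h-j|\le m$. Each vertex belongs to at most $2m+1$ of the graphs $W_j$.

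\begin{lemma}\label{levels}
Let $W$ be a simply connected 2-complex with a height function, and suppose that its attaching maps have length at most $m$. Let $u$ and $v$ be vertices that are joined by an edge path on which $h\geq j$, and also by an edge path on which $h\le j$. Then $u$ and $v$ lie in the same component of $W_j$.
\end{lemma}

\begin{proof}
Let $A$ be the union of the closed cells that contain a vertex with $h\geq j$. Let $B$ be the union of those that contain a vertex with $h\le j$. Then $W=A\cup B$, and the 1-skeleton of $A\cap B$ lies in $W_j$. Since $H_1(W)=0$, the Mayer--Vietoris map $H_0(A\cap B)\to H_0(A)\oplus H_0(B)$ is injective. By hypothesis it sends the class of $u-v$ to zero.
\end{proof}

\begin{lemma}\label{detours}
Let $\gamma$ be a geodesic edge path in $\tild X$ through a vertex $p$, and let $n\geq1$ be an integer. Suppose that the endpoints of $\gamma$ are joined by an edge path $\beta$ that stays at distance at least $n$ from $p$. Then
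\[
n^2\le(2m+1)\,C\,(|\gamma|+|\beta|).
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{relative cores}, with $H$ trivial, to the loop formed by $\gamma$ and $\beta$. The loop factors through a simply connected complex $Y\to\tild X$ with at most $C(|\gamma|+|\beta|)$ vertices. Give $Y$ the height function obtained by pulling back the distance from $p$.

For $1\le j\le n$, consider the two vertices of $\gamma$ at distance $j$ from $p$. Their images in $Y$ are joined through $p$ by a path with $h\le j$, and through $\beta$ by a path with $h\geq j$. By Lemma~\ref{levels} they are joined in $Y_j$. They are at distance $2j$ in $\tild X$, so $Y_j$ has at least $2j+1$ vertices. Summing over $j$ gives the inequality.
\end{proof}

\begin{theorem}\label{hyperbolic}
The group $\pi_1(X)$ is hyperbolic.
\end{theorem}

\begin{proof}
We follow the usual passage from a linear isoperimetric inequality to slim triangles~\cite[Chapter III.H]{BH}. Consider a geodesic triangle whose corners $x,y,z$ are vertices of $\tild X$. Let $n$ be the greatest distance from a vertex on one side to the union of the other two. Suppose that $n\geq1$, and that it is attained at $p\in[x,y]$. Call a path \emph{remote} if it stays at distance at least $n$ from $p$. The sides $[x,z]$ and $[y,z]$ are remote.

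Let $a\in[x,p]$ be at distance $\min\{2n,d(x,p)\}$ from $p$, and define $b\in[p,y]$ in the same way. Let $a'$ and $b'$ be nearest vertices to $a$ and $b$ on $[x,z]\cup[y,z]$. Geodesics $[a,a']$ and $[b,b']$ are remote and have length at most $n$. We will join $a$ to $b$ by a remote path of length at most $22n$.

First we show that $a'\in[x,z]$ or $b'\in[y,z]$. If not, then $a\ne x$ and $b\ne y$, so $d(a,b)=4n$. Also $b'\in[x,z]$, and therefore
\[
d(x,a)+3n+d(b',z)\le d(x,z)\le d(x,a)+n+d(a',z).
\]
Thus $d(a',z)\geq d(b',z)+2n$. The symmetric inequality also holds, which is a contradiction. So we may assume that $a'\in[x,z]$.

If $b'\in[x,z]$, then the path from $a$ to $b$ through $a'$ and $b'$ is remote and has length at most $8n$. Suppose instead that $b'\in[y,z]$. Let $w\in[a',z]$ be at distance $\min\{6n,d(a',z)\}$ from $a'$, and let $w'$ be a nearest vertex to $w$ on $[x,y]\cup[y,z]$. If $w=z$, then $w'=z$. Otherwise
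\[
d(x,w)=d(x,a')+6n\geq d(x,p)+3n.
\]
In both cases the path from $a$ to $w'$ through $a'$ and $w$ is remote and has length at most $8n$. If $w'\in[y,z]$, continue along this side to $b'$ and then to $b$. This adds at most $14n$ to the length. If $w'\notin[y,z]$, then $w'\in[x,y]$ and $d(x,w')\geq d(x,p)+2n$. So $w'\in[b,y]$, and we continue along this segment to $b$, adding at most $12n$.

Lemma~\ref{detours}, applied to $\gamma=[a,b]$, now gives $n^2\le26(2m+1)Cn$. Hence geodesic triangles are uniformly slim.
\end{proof}

\section{Quasiconvex subgroups}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{hyperbolic} it remains to bound the quasiconvexity constant. Let $\Theta\to X_H$ be a wedge of loops of total length $N$ generating $H$. On $\tild X$ define $h(v)=d(v,H\tilde o)$. This height function descends to $X_H$, where it is the distance from $o$. We pull it back to every complex that maps to $X_H$.

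Let $\gamma$ be a geodesic edge path with endpoints in $H\tilde o$. Let $p$ be a vertex of $\gamma$ of greatest height, and put $n=h(p)$ and $k=\lfloor n/4\rfloor$. We must bound $k$ by a multiple of $N$, so assume that $k\geq N$. In particular $n\le7k$.

Starting at $p$, walk along $\gamma$ in each direction until the height drops to $2k$ or $2n$ steps have been taken, whichever happens first. Call the two stopping points $a$ and $b$. Choose shortest paths $\lambda_a$ and $\lambda_b$ from $a$ and $b$ to $H\tilde o$. The height decreases by one at each step of these paths. The concatenation
\[
\eta=\bar\lambda_a\,[a,b]\,\lambda_b
\]
has length at most $6n$ and projects to a loop at $o$ in $X_H$.

For $k\le j\le2k$, let $u_j$ and $v_j$ be the vertices of height $j$ on $\lambda_a$ and $\lambda_b$. If $h(a)=2k$, then $d(p,a)\geq2k$ and $d(a,u_j)\le k$. Otherwise $d(p,a)=2n$ and $d(a,u_j)\le n$. In both cases $d(p,a)-d(a,u_j)\geq k$. The same holds for $b$ and $v_j$. Since $d(a,b)=d(a,p)+d(p,b)$, we obtain
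\begin{equation}\label{apart}
d(u_j,v_j)\geq2k.
\end{equation}

Apply Theorem~\ref{relative cores} to the wedge of $\Theta$ with the projection of $\eta$. We obtain a complex $Y\to X_H$ with fundamental group $H$ and with at most $C(N+6n)\le43Ck$ vertices. By the pigeonhole principle there is a level $j\in[k,2k]$ such that $Y_j$ has at most
\[
B=43(2m+1)C
\]
vertices. Fix this $j$.

The universal cover $\tild Y$ is the pullback of the covering $\tild X\to X_H$, so $\eta$ lifts to $\tild Y$. Let $u$ and $v$ be the vertices of the lift that correspond to $u_j$ and $v_j$. The part of the lift between them has $h\geq j$, and its initial and terminal parts have $h\le j$. The two endpoints of the lift lie in the preimage of the image of $\Theta$. This preimage is connected, because $\pi_1(\Theta)\to\pi_1(Y)$ is surjective, and on it $h\le N\le j$. Thus $u$ and $v$ are also joined by a path with $h\le j$. By Lemma~\ref{levels} they lie in a single component $\tild T$ of $\tild Y_j$. This component covers a component $T$ of $Y_j$. There are two cases.

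If every loop in $T$ is null-homotopic in $Y$, then $\tild T\to T$ is an isomorphism. So $u$ and $v$ are joined by a path of length less than $B$, and \eqref{apart} gives $2k<B$.

Otherwise, some embedded cycle in $T$ is not null-homotopic in $Y$. It has length at most $B$, and its vertices have height at least $k-m$. Its image in $X_H$ is not null-homotopic either. Corollary~\ref{short loops} gives $k-m\le C(N+B)$.

In both cases $k$ is at most a constant multiple of $N$, where the constant depends only on $X$. Since $n\le4k+3$, the theorem follows.
\end{proof}

Finally, we recall Wise's definition~\cite{wise-sectional}. An \emph{angled} 2-complex has a real number $\angle c$ assigned to each corner $c$. The curvature of a 2-cell is $2\pi-\sum(\pi-\angle c)$, with the sum taken over its corners. The curvature of a subgraph $L$ of a link is
\[
\kappa(L)=2\pi-\pi\chi(L)-\sum_{c\in L}\angle c.
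\]
The complex has \emph{negative sectional curvature} if every 2-cell has nonpositive curvature, and $\kappa(L)<0$ for every connected subgraph $L$ of a link that has at least one edge and no vertex of valence one. That sectional curvature controls irreducible curvature was observed in~\cite{wilton-survey}. We include the short argument.

\begin{proof}[Proof of Corollary~\ref{sectional}]
Our proof of Theorem~\ref{main} used only \eqref{negative}, so it suffices to check this inequality. As $X$ is finite, there is $\kappa_0>0$ such that $\kappa(L)\le-\kappa_0$ for every subgraph $L$ as in the definition.

Let $(\Delta,S)$ be essential and visibly irreducible, and pull back the angles to it. For each vertex $v$ of $\Delta$, the link $\Lk(v)$ maps to a link of $X$, injectively on edges. Its image $L$ is connected, has an edge, and has no vertex of valence one. Moreover $\chi(L)\le\chi(\Lk(v))$. Therefore $\kappa(\Lk(v))\le\kappa(L)\le-\kappa_0$.

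Adding the curvatures of the links of $\Delta$ to those of the 2-cells of $X$, the latter counted with the degrees by which $S$ covers them, gives $2\pi\tau(\Delta,S)$. Hence $2\pi\tau(\Delta,S)\le-\kappa_0V$, where $V$ is the number of vertices of $\Delta$. The corners at a single vertex have total weight at most $\Area(X)$, so $\Area(\Delta,S)\le V\Area(X)$. This proves \eqref{negative}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{benois} M.~Benois, \emph{Parties rationnelles du groupe libre}, C. R. Acad. Sci. Paris S\'er. A \textbf{269} (1969).

\bibitem{BHKLM} E.~A. Bering IV, J.~Heikamp, J.~Kohav, N.~Lazarovich, and Z.~Munro, preprint on ascending chains in 3-manifold groups and relatively hyperbolic groups, 2026.

\bibitem{BL} E.~A. Bering IV and N.~Lazarovich, \emph{Ascending chains of free subgroups in closed hyperbolic and graph 3-manifold groups}, arXiv:2111.11777.

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

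\bibitem{higman} G.~Higman, \emph{A finitely related group with an isomorphic proper factor group}, J. London Math. Soc. \textbf{26} (1951).

\bibitem{KM} I.~Kapovich and A.~Myasnikov, \emph{Stallings foldings and subgroups of free groups}, J. Algebra \textbf{248} (2002).

\bibitem{KK} D.~Kielak and P.~Kropholler, \emph{Isoperimetric inequalities for Poincar\'e duality groups}, Proc. Amer. Math. Soc. \textbf{149} (2021).

\bibitem{KL} J.~Kohav and N.~Lazarovich, \emph{Ascending chains of free quasiconvex subgroups}, arXiv:2405.13534.

\bibitem{linton-hierarchies} M.~Linton, \emph{One-relator hierarchies}, Duke Math. J. \textbf{174} (2025).

\bibitem{linton-tori} M.~Linton, \emph{The geometry of subgroups of mapping tori of free groups}, preprint, 2025.

\bibitem{LW-negative} L.~Louder and H.~Wilton, \emph{Negative immersions for one-relator groups}, Duke Math. J. \textbf{171} (2022).

\bibitem{LW-uniform} L.~Louder and H.~Wilton, \emph{Uniform negative immersions and the coherence of one-relator groups}, Invent. Math. \textbf{236} (2024).

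\bibitem{mccammond-wise} J.~P. McCammond and D.~T. Wise, \emph{Coherence, local quasiconvexity, and the perimeter of 2-complexes}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem{openai} OpenAI, \emph{Baumslag--Solitar-free one-relator groups are hyperbolic}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{stallings} J.~R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983).

\bibitem{takahasi} M.~Takahasi, \emph{Note on chain conditions in free groups}, Osaka Math. J. \textbf{3} (1951).

\bibitem{wilton-survey} H.~Wilton, \emph{Rational curvature invariants of 2-complexes}, arXiv preprint, 2022.

\bibitem{wilton-rationality} H.~Wilton, \emph{Rationality theorems for curvature invariants of 2-complexes}, arXiv preprint, 2022.

\bibitem{wise-sectional} D.~T. Wise, \emph{Sectional curvature, compact cores, and local quasiconvexity}, Geom. Funct. Anal. \textbf{14} (2004).

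\bibitem{wise-invitation} D.~T. Wise, \emph{An invitation to coherent groups}, in What's next? The mathematical legacy of William P. Thurston, Ann. of Math. Stud. \textbf{205}, Princeton University Press, 2020.

\end{thebibliography}

\end{document}
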